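\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\sph}{{\mathbb S}^{d-1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Phase shifts of non-convex obstacles]{Phase shifts of non-convex obstacles and periodic rays of algebraic billiards}
\author{Claude}
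\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirichlet scattering matrix of a piecewise smooth obstacle in $\R^d$ is studied at high energies, without convexity, non-trapping or non-periodicity assumptions. The density of its eigenvalues is expressed through the billiard scattering map. The eigenvalues are equidistributed for every finite union of disjoint balls and for almost every smooth obstacle, but not for all smooth obstacles. For piecewise algebraic boundaries whose leading forms are not divisible by $\abs{x}^2$, the oscillating terms in the density are shown to vanish. For such boundaries the argument also proves Ivrii's conjecture on periodic billiard trajectories.
\end{abstract}

\maketitle

\section{Main results and discussion}

\subsection{Main results}
Let $K\subset\R^d$, $d\geq2$, be a compact set with connected complement $\Omega$, and put $n=d-1$. We call $K$ an \emph{obstacle} if $\partial K$ has finite $n$-dimensional Hausdorff measure and becomes a $C^\infty$ hypersurface $Y$ after the removal of a closed set of measure zero. Thus corners, cusps and screens are allowed. A \emph{smooth} obstacle is the closure of an open set with $C^\infty$ boundary. Let $S(k)$ be the scattering matrix of the Dirichlet Laplacian in $\Omega$ at the energy $k^2$ (see Section~\ref{sec.S}). Its eigenvalues lie on the unit circle $\T$, and their arguments are the \emph{phase shifts}. We ask how they are distributed as $k\to\infty$.

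We write an oriented line as $\ell=(\w,\xi)$, where $\w\in\sph$ is its direction and $\xi\in\w^\perp$ is its point closest to the origin. The space $\calL$ of lines carries the measure $\dd\ell=\dd\xi\,\dd\w$. Let $\calL_K$ be the set of lines that meet $K$, and let $m$ be the normalised Lebesgue measure on $\T$. A \emph{test function} is a function $\varphi\in C(\T)$ with $\abs{\varphi(z)}\leq C\abs{z-1}^2$. The phase shifts are called \emph{equidistributed} if for all test functions
\begin{equation}
\label{equi}
\lim_{k\to\infty}(2\pi/k)^{n}\Tr\varphi(S(k))=\abs{\calL_K}\int_\T\varphi\,\dd m .
\end{equation}

A \emph{chain} on a hypersurface $Y$ consists of lines $\ell_j=(\w_j,\xi_j)$, $0\leq j\leq N$, and vertices $x_1,\dots,x_N\in Y$ such that $\ell_{j-1}$ meets $Y$ transversally at $x_j$ and $\ell_j$ is its mirror image in the tangent plane there. We set
\begin{equation}
\label{defT}
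T=\sum_{j=1}^N x_j\cdot(\w_{j-1}-\w_j).
\end{equation}
The chain is \emph{closed} if $N\geq1$ and $\ell_N=\ell_0$. In that case $T$ is the signed perimeter
\begin{equation}
\label{perim}
T=\sum_{j=1}^N(x_{j+1}-x_j)\cdot\w_j,\qquad x_{N+1}=x_1 .
\end{equation}

For almost every $\ell$, the billiard ray arriving from infinity along $\ell$ traces a chain and leaves along a line $\kappa(\ell)$ (Lemma~\ref{lem.reg}). The value $T(\ell)$ of \eqref{defT} on this chain is the sojourn time of the ray. If $\ell$ is a periodic point of the \emph{scattering map} $\kappa$ with least period $q$, we put $\tau(\ell)=\sum_{j=0}^{q-1}T(\kappa^j\ell)$. Almost every periodic line also has a Maslov factor $\gamma(\ell)\in\{\pm1,\pm i\}$, defined in Section~\ref{sec.mom}. Let $\mu_{\ell,k}$ be the uniform probability measure on the $q$ solutions of
$$
z^q=\gamma(\ell)e^{ik\tau(\ell)}
$$
if $\ell$ is periodic, and let $\mu_{\ell,k}=m$ otherwise.

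\begin{theorem}
\label{thm.1}
For every obstacle $K$ there is a set $E\subset(0,\infty)$ of finite measure such that for all test functions $\varphi$,
\begin{equation}
\label{main}
(2\pi/k)^{n}\Tr\varphi(S(k))=\int_{\calL_K}\int_\T\varphi\,\dd\mu_{\ell,k}\,\dd\ell+o(1),
\qquad k\to\infty,\quad k\notin E.
\end{equation}
If $K$ is smooth and the periodic billiard trajectories in $\Omega$ have measure zero, one can take $E=\varnothing$.
\end{theorem}

The right side of \eqref{main} depends on $k$ only through closed chains with $T\neq0$. Our second result shows that these are negligible for a wide class of algebraic mirrors.

\begin{theorem}
\label{thm.2}
Let $P$ be a real polynomial on $\R^d$ which satisfies one of the conditions
\begin{enumerate}[\rm (A)]
\item the homogeneous part of $P$ of highest degree is not divisible by $\abs{x}^2$;
\item $d=2$ and $P$ is a product of equations of lines and circles.
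\end{enumerate}
Then the initial lines of closed chains on $\{P=0,\ \nabla P\neq0\}$ with $T\neq0$ form a null set.
\end{theorem}

The third result answers the equidistribution question. It uses the following notion. Let $G$ be a bounded open set, and let $\Phi\in C^\infty(\overline G)$ have no zeros on $\partial G$ and no critical zeros in $G$. Put $\Phi_a=\Phi+\sum_\alpha a_\alpha x^\alpha$, where the $a_\alpha$ are independent and uniformly distributed on $[-\delta_\alpha,\delta_\alpha]$. The numbers $\delta_\alpha>0$ are taken so small that the series converges in $C^\infty(\overline G)$ and $\Phi_a$ retains both properties of $\Phi$. We call $\{\Phi_a=0\}$ a \emph{random perturbation} of the hypersurface $\{\Phi=0\}$.

\begin{theorem}
\label{thm.3}
\begin{enumerate}[\rm (i)]
\item The phase shifts of every finite union of disjoint closed balls are equidistributed. The same holds almost surely after a random perturbation of the boundary of any smooth obstacle.
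\item Let $K$ be a semialgebraic obstacle with $\partial K\subset\{P=0\}$, where $P$ satisfies {\rm(A)} or {\rm(B)}. Then the left side of \eqref{main} tends to $\int\varphi\,\dd\mu$ as $k\to\infty$, $k\notin E$, where $\mu$ is a multiple of $m$ plus a measure carried by the roots of unity. If $K$ is convex with non-empty interior, then $\mu=\abs{\calL_K}m$. If $K$ is smooth, one can take $E=\varnothing$.
\item In every dimension $d\geq2$ there is a smooth connected obstacle whose phase shifts are not equidistributed.
\end{enumerate}
\end{theorem}

\subsection{Discussion}

\emph{Counting eigenvalues:}
The number $\abs{\calL_K}$ is the area of the shadow of $K$ on $\w^\perp$, integrated over $\w$. By \eqref{equi}, a closed arc $\iota\not\ni1$ contains $(k/2\pi)^n\abs{\calL_K}m(\iota)+o(k^n)$ eigenvalues. Theorem~\ref{thm.3}(i) applies in particular to the three-disc system, the standard model of chaotic scattering.

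\emph{The conjectures of Ivrii and Weyl:}
Ivrii \cite{Iv} conjectured that the periodic trajectories of a Euclidean billiard have measure zero. Apart from a null set of trajectories which are tangent to the boundary or meet its singularities, a periodic trajectory is a closed chain, and by \eqref{perim} $T$ is its length. Hence \emph{Ivrii's conjecture holds for every domain whose boundary lies in $\{P=0\}$ with $P$ as in Theorem~\ref{thm.2}}. If such a domain is bounded and smooth, Weyl's conjecture on the second term of the eigenvalue asymptotics follows (Proposition~\ref{prop.ivrii}).

Condition (A) holds for a product if it holds for each factor. It therefore covers any boundary assembled from finitely many pieces of hyperplanes, non-spherical quadrics and graphs of polynomials, and any polynomial spline curve in the plane. It also covers $P=x_1^{4p}+\dots+x_d^{4p}+Q$ with an arbitrary $Q$ of degree less than $4p$. We do not know how to treat all algebraic hypersurfaces, and the conjecture for $C^\infty$ boundaries is not addressed here.

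\emph{Invisibility and the cross section:}
If $\ell\in\calL_K$ and $\kappa(\ell)=\ell$, then
$$
T(\ell)=\sum_{j=1}^{N-1}\abs{x_{j+1}-x_j}(1-\w_j\cdot\w_0)>0 .
$$
So for $K$ as in Theorem~\ref{thm.3}(ii) these invisible rays form a null set, which confirms Plakhov's invisibility conjecture (see \cite{Pl,Gl}) for such bodies. Taking $\varphi(z)=\abs{z-1}^2$ in \eqref{main}, we get $(2\pi/k)^n\norm{S(k)-I}_{HS}^2\to2\abs{\calL_K}$ for $k\notin E$. That is, after averaging over directions, the total cross section tends to twice the area of the shadow. For strictly convex bodies this goes back to \cite{MT}.

\emph{Related work:}
A uniform density of phase shifts underlies the physical theory of Bl\"umel, Doron and Smilansky \cite{BS,DS}. It was established for semiclassical potentials, under dynamical hypotheses, in \cite{DGHH,GHZ}, and by Ingremeau \cite{In} in the presence of trapping. The closest result to ours is that of Gell-Redman and Ingremeau \cite{GI}. They prove \eqref{equi} for smooth convex obstacles of positive curvature, assuming that the interior periodic trajectories have measure zero. We know of no earlier result for non-convex obstacles.

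The link between $S(k)$, $\kappa$ and $T$ is due to Guillemin \cite{Gu}; see also \cite{Al}. The periodic part of \eqref{main} is analogous to Safarov's oscillating term in the Weyl law \cite{SV}. That trapping is harmless outside a small set of frequencies was shown in \cite{LSW}; see also \cite{CS}.

Ivrii's conjecture was known for convex analytic domains and for piecewise concave ones (see \cite{SV}), for generic smooth domains \cite{PS}, for period three \cite{Ry,Vo}, and for period four in the plane \cite{GK}. Glutsyuk \cite{Gl} proved it under condition (A) for $d=2$ and \emph{odd} periods, and Weinreich \cite{We} proved it for generic algebraic plane curves. The idea of passing to complex isotropic lines is Glutsyuk's. The new point in Theorem~\ref{thm.2} is the behaviour of $T$ near these lines, which gives all periods and all dimensions.

\subsection{Key steps of the proofs}
We start from the idea of Bulger and Pushnitski \cite{BP}. They view the magnetic scattering matrix as a semiclassical operator with $h=k^{-1}$ and phase space $\calL$. They read off its phase from approximate solutions, compute moments, and conclude by the Weierstrass theorem. In their setting lines are not deflected, and $\mu_{\ell,k}$ is the point mass at $e^{iM(\ell)}$, where $M(\ell)$ is the integral of the vector potential along $\ell$. Here $kT$ takes the place of $M$.

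For a general obstacle we have neither a global parametrix nor a polynomial resolvent bound. We therefore compute moments in wave packets, one line at a time, so that glancing, diffracted and trapped rays can be ignored. Resonances are removed by a projection of rank $o(k^n)$. This is done in Sections~\ref{sec.b} and~\ref{sec.c}.

Like $M$, the phase $T$ changes sign when all orientations are reversed. For algebraic mirrors this reversal can be produced by analytic continuation around the isotropic lines, so $T$ cannot be a non-zero constant. This is the content of Section~\ref{sec.d}.

\section{The scattering matrix as a quantised billiard map}
\label{sec.b}
Let $B_r=\{\abs{x}<r\}$ and $\jap{x}=(1+\abs{x}^2)^{1/2}$. By scaling, we assume in Sections~\ref{sec.b} and~\ref{sec.c} that $K\subset B_{1/2}$.

\subsection{The scattering map}
By transversality, a chain is locally a smooth function of $\ell_0$, and countably many such local families contain all chains. Put $\lambda_j=\xi_j\cdot\dd\w_j$; here $\xi_j$ may be replaced by any point of $\ell_j$. Since $\w_{j-1}-\w_j$ is normal to $Y$,
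\begin{equation}
\label{dT}
\dd T=\lambda_0-\lambda_N+\sum_j(\w_{j-1}-\w_j)\cdot\dd x_j=\lambda_0-\lambda_N .
\end{equation}
In particular, $\ell_0\mapsto\ell_N$ is locally symplectic and preserves $\dd\ell$.

Call $\ell$ \emph{regular} if the ray arriving along $\ell$ meets $K$ finitely many times (possibly never), always transversally at points of $Y$. Regular lines form an open set on which $\kappa$ is smooth.

\begin{lemma}
\label{lem.reg}
For almost every $\ell$, all the lines $\ell,\kappa(\ell),\kappa^2(\ell),\dots$ are regular.
\end{lemma}
\begin{proof}
The lines which meet $\partial K\setminus Y$ or are tangent to $Y$ form a null set. Local diffeomorphisms pull null sets back to null sets, so almost no ray has a leg on such a line. Let $A$ be the set of the remaining lines whose rays are reflected infinitely often. For each $j$, the map $\ell\mapsto(x_j,\w_{j-1})$ sends $A$ to $Y\times\sph$. It preserves measure if the target is given the finite measure $\abs{\w\cdot\mathbf n(x)}\dd x\,\dd\w$, where $\mathbf n$ is a unit normal. The pair $(x_j,\w_{j-1})$ determines the past of the ray, so these maps are injective and have disjoint images. Hence $\abs{A}=0$. Finally, preimages of null sets under $\kappa$ are null.
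\end{proof}

\subsection{The scattering matrix}
\label{sec.S}
We say that $u$ has \emph{data} $(g_-,g_+)$ if, as $r\to\infty$,
$$
u(r\theta)=r^{-n/2}\bigl(e^{-i(kr-\pi n/4)}g_-(-\theta)+e^{i(kr-\pi n/4)}g_+(\theta)+o(1)\bigr),
$$
and this relation can be differentiated in $r$. For $g\in C^\infty(\sph)$, the free wave
$$
W_0g(x)=(k/2\pi)^{n/2}\int_{\sph}e^{ikx\cdot\theta}g(\theta)\,\dd\theta
$$
has data $(g,g)$. We understand the Dirichlet condition as $\chi u\in H^1_0(\Omega)$ for all $\chi\in C_0^\infty(\R^d)$. The exterior Dirichlet problem is well posed for any compact $K$ with connected complement (see e.g.\ \cite{CS}). Hence for $g\in L^2(\sph)$ there is a unique solution $Wg$ of $(\Delta+k^2)u=0$ in $\Omega$ which satisfies the Dirichlet condition and is such that $Wg-W_0g$ is outgoing. By definition, for smooth $g$ its data are $(g,S(k)g)$. The operator $S=S(k)$ is unitary in $L^2(\sph)$, and $S-I$ has a smooth kernel.

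Suppose that $u$ satisfies the Dirichlet condition and has data $(g_-,g_+)$, and that $F=(\Delta+k^2)u$ satisfies $\jap{x}^dF\in L^2(\Omega)$. Then Green's formula gives
\begin{equation}
\label{green}
2ik\,(S^*g_+-g_-,\,g)_{L^2(\sph)}=(F,Wg)_{L^2(\Omega)} .
\end{equation}

\subsection{Resonant states}
Fix a bounded open set $D\supset B_4$. Let $N_D(k)$ be the number of Dirichlet eigenvalues of $D\setminus K$ in $[k^2-k^{-d},k^2+k^{-d}]$.

\begin{lemma}
\label{lem.res}
For all large $k$ there is an orthogonal projection $\Pi=\Pi(k)$ in $L^2(\sph)$ with
$$
\rank\Pi\leq N_D(k),\qquad \norm{\jap{x}^{-d}W(I-\Pi)}_{L^2(\sph)\to L^2(\Omega)}\leq Ck^{2d+2}.
$$
\end{lemma}
\begin{proof}
1) Let $v=Wg$, $w=v-W_0g$ and $\norm{v}_*=\norm{v}_{L^2(\Omega\cap B_2)}$. Let $w_l$ be the component of $(S-I)g$ in the spherical harmonics of degree $l$, so that $\sum\norm{w_l}^2\leq4\norm{g}^2$. Separation of variables gives, for $r\geq1$,
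$$
\int_{\abs{x}=r}\abs{w}^2=\sum_l\beta_l(kr)^2\norm{w_l}^2,
\qquad \beta_l(s)=(\pi s/2)^{1/2}\abs{H^{(1)}_{\nu}(s)},\quad \nu=l+\tfrac d2-1 .
$$
By \cite[\S13.74]{Wa}, $\beta_l(s)^2\leq(1-\nu^2/s^2)^{-1/2}$ for $s>\nu$, and $\beta_l$ is non-increasing if $\nu\geq1/2$. Thus $\beta_l(kr)\leq2$ for $\nu\leq3k/2$ and $r\geq2$.

If $\nu>3k/2$, Bessel's equation gives $\beta_l''\geq((\nu^2-\frac14)s^{-2}-1)\beta_l\geq\beta_l/4$ on $[k,5k/4]$. Since $\beta_l'\leq0$, it follows that $\beta_l(s)\geq\beta_l(5k/4)\cosh(5k/8-s/2)$ on this interval. So $\beta_l(kr)\leq2e^{-k/16}\beta_l(kr')$ for $r\geq2$ and $1\leq r'\leq9/8$. Using also $\abs{W_0g}\leq Ck^{n/2}\norm{g}$, we obtain
\begin{equation}
\label{ext}
\norm{\jap{x}^{-d}v}_{L^2(\abs{x}>2)}\leq Ck^{n/2}\norm{g}+Ce^{-k/16}\norm{v}_* .
\end{equation}

2) Let $\Pi$ be the spectral projection of $\abs{1_{B_2}W}$ corresponding to $(k^{2d+2},\infty)$. The norm bound follows from \eqref{ext}. Take $\chi\in C_0^\infty(B_4)$ equal to $1$ on $B_3$. For a non-zero $g$ in the range of $\Pi$, the function $\chi v$ is non-zero and lies in the domain of the Dirichlet Laplacian of $D\setminus K$. By the interior gradient estimate and \eqref{ext},
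$$
\norm{(\Delta+k^2)\chi v}\leq Ck\norm{v}_{L^2(2<\abs{x}<5)}\leq Ck^{n/2-2d-1}\norm{v}_*<k^{-d}\norm{\chi v}.
$$
By the spectral theorem, a space of such functions has dimension at most $N_D(k)$.
\end{proof}

Combining the lemma with \eqref{green}, we get
\begin{equation}
\label{quasi}
\norm{(I-\Pi)(S^*g_+-g_-)}\leq Ck^{2d+1}\norm{\jap{x}^dF}.
\end{equation}

\subsection{Wave packets}
Put $\e=k^{-1/2}$. Given $\ell=(\w,\xi)$, we use the chart $\theta(y)=y+(1-\abs{y}^2)^{1/2}\w$ on the sphere, where $y\in\w^\perp\cong\R^n$. A \emph{packet on $\ell$ with profile $f_0$} is a family of functions
$$
g(\theta(y))=\e^{-n/2}e^{-ik\xi\cdot y}\zeta(y)f_\e(y/\e),
$$
extended by zero. Here $\e\mapsto f_\e$ is a smooth map of $[0,1]$ to the Schwartz space $\calS$, and the cut-off $\zeta$ equals $1$ near $0$.

A change of $\zeta$ alters $g$ by $O(k^{-\infty})$. We have $\norm{g}\to\norm{f_0}$, and packets on distinct lines are asymptotically orthogonal. If $\delta>0$ is small and $\zeta$ is supported in $\{\abs{y}<\delta/4\}$, integration by parts in $y$ gives
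\begin{equation}
\label{away}
\partial^\alpha W_0g(x)=O\bigl((k\jap{x})^{-\infty}\bigr)\quad\text{for }\dist(x,\ell)\geq\delta\jap{x}.
\end{equation}

Fix a real radial function $\phi\in C_0^\infty(\{\abs{y}<1/2\})$ with $\norm{\phi}=1$, and put
$$
e_\ell(\theta(y))=\e^{-n/2}e^{-ik\xi\cdot y}(1-\abs{y}^2)^{1/2}\phi(y/\e).
$$
This is a packet with profile $\phi$, and $\norm{e_\ell}\leq1$. Plancherel's theorem gives
$$
(k/2\pi)^n\int_{\w^\perp}\abs{(g,e_\ell)}^2\dd\xi=\int\abs{g(\theta(y))}^2\e^{-n}\phi(y/\e)^2\dd y .
$$
By rotation invariance, the integral of this over $\w$ is $\norm{g}^2$. Hence for any trace class operator $A$,
\begin{equation}
\label{trace}
(2\pi/k)^n\Tr A=\int_\calL(Ae_\ell,e_\ell)\,\dd\ell .
\end{equation}

We need the following facts about the metaplectic group $\mathrm{Mp}$.

\begin{proposition}[{\cite[Chapter I]{Le}}]
\label{prop.mp}
Let $Q(z,y)$ be a real quadratic form on $\R^n\times\R^n$ with $\det Q''_{zy}\neq0$. Then the operator
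$$
f\mapsto e^{-i\pi n/4}(2\pi)^{-n/2}\abs{\det Q''_{zy}}^{1/2}\int e^{iQ(z,y)}f(y)\,\dd y
$$
is a power of $i$ times an element of $\mathrm{Mp}$ lying over the linear map $(y,-Q'_y)\mapsto(z,Q'_z)$. The elements of $\mathrm{Mp}$ are unitary and are automorphisms of $\calS$. Those lying over the identity are $\pm I$.
\end{proposition}

The next lemma is a version of the reflection law for Gaussian beams \cite{Ra}.

\begin{lemma}
\label{lem.refl}
Let $\ell$ meet $Y$ transversally at $x_0$, and let $\ell'=(\w',\xi')$ be the reflected line. There is an operator $U\in i^{\mathbb Z}\mathrm{Mp}$, lying over the differential of the map $\ell\mapsto\ell'$, with the following property. For any packet $g$ on $\ell$ with profile $f_0$ there is a packet $g'$ on $\ell'$ with profile $Uf_0$ such that
$$
W_0g+e^{ikx_0\cdot(\w-\w')}W_0g'=O(k^{-\infty})
$$
in the $C^\infty$ topology on a neighbourhood of $x_0$ in $Y$.
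\end{lemma}
\begin{proof}
Write $Y$ as a graph $x(z)=x_0+z+O(\abs{z}^2)$, $z\in T_{x_0}Y$. Since $x_0-\xi$ is parallel to $\w$,
$$
(x(z)-\xi)\cdot\theta(y)=(x_0+z)\cdot\w+\Psi(z,y),\qquad \Psi=O(\abs{z}^2+\abs{y}^2).
$$
The quadratic part $Q$ of $\Psi$ has the mixed term $z\cdot y$, so $\abs{\det Q''_{zy}}=\abs{\w\cdot\mathbf n(x_0)}\neq0$. For small $z$,
$$
W_0g(x(z))=\e^{-n/2}e^{ik(x_0+z)\cdot\w}(B_\e f_\e)(z/\e),
$$
where
$$
B_\e f(z)=(2\pi)^{-n/2}\int e^{i\psi}b(\e z,\e y)f(y)\,\dd y,\qquad \psi=\e^{-2}\Psi(\e z,\e y).
$$
Here $b\in C_0^\infty$ has small support and $b(0,0)=1$.

On the support of the integrand, $\psi$ is smooth up to $\e=0$ and all its derivatives grow at most polynomially in $(z,y)$. Its derivatives of order at least two in $(z,y)$ are bounded, and $\abs{z}\leq C(\abs{\nabla_y\psi}+\abs{y})$. Integration by parts in $y$ therefore shows that $B_\e$ takes smooth families in $\calS$ to smooth families in $\calS$.

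Define $B'_\e$ in the same way for $\ell'$. Since $z\cdot\w=z\cdot\w'$, we must solve $B'_\e f'_\e=-B_\e f_\e+O(\e^\infty)$. As $B_0'$ is invertible, the Taylor coefficients of $f'_\e$ can be found one after another, and Borel's lemma yields $f_\e'$. The profile is $Uf_0$ with $U=-(B_0')^{-1}B_0$.

The determinants for $\ell$ and $\ell'$ have the same modulus, so $U\in i^{\mathbb Z}\mathrm{Mp}$ by Proposition~\ref{prop.mp}. Use the canonical coordinates $(y,-x\cdot\partial_y\theta)$ for the line through $x$ with direction $\theta(y)$. Then the function $x(z)\cdot\theta(y)$ generates the map which sends a line to its intersection with $Y$ and the tangential part of its direction, and $Q$ generates the differential of this map. A line and its reflection have the same image, so $U$ lies over the differential of the reflection.
\end{proof}

\subsection{The action of the scattering matrix on packets}
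For a regular line $\ell$, let $U_\ell$ be the product of the operators $U$ along its ray. It lies over the differential $D\kappa(\ell)$.

\begin{lemma}
\label{lem.S}
Let $g$ be a packet with profile $f$ on a regular line $\ell$. Then there is a packet $g^+$ on $\kappa(\ell)$ with profile $U_\ell f$ such that
$$
\norm{Sg-e^{ikT(\ell)}g^+}\leq2\norm{\Pi g}+o(1),\qquad k\to\infty .
$$
\end{lemma}
\begin{proof}
1) Let $\ell_0=\ell,\dots,\ell_N=\kappa(\ell)$ be the chain of the ray. Lemma~\ref{lem.refl} gives functions $g_0=g$, $g_1,\dots$, $g_N=e^{ikT(\ell)}g^+$, each a unimodular multiple of a packet on the corresponding line, such that $W_0g_{j-1}+W_0g_j=O(k^{-\infty})$ on $Y$ near $x_j$.

Let $G_j$ be the component of $\Omega\cap\{\dist(x,\ell_j)<2\delta\jap{x}\}$ which contains the $j$th leg of the ray. For small $\delta$, its closure meets $K$ only in small patches of $Y$ around the ends of that leg. Shrink the cut-offs so that \eqref{away} holds. Take $\eta\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
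$$
u=\sum_{j=0}^N1_{G_j}\,\eta\Bigl(\frac{\dist(x,\ell_j)}{\delta\jap{x}}\Bigr)W_0g_j .
$$
By \eqref{away}, $(\Delta+k^2)u=O((k\jap{x})^{-\infty})$ in $\Omega$. The boundary values of the terms $j-1$ and $j$ cancel near $x_j$ up to $O(k^{-\infty})$ in $C^\infty$. Subtracting an extension of each of these errors, supported near $x_j$ on the illuminated side of $Y$, we arrange the Dirichlet condition. The data of $u$ are $(g_0,g_N)$.

2) By \eqref{quasi}, $(I-\Pi)(S^*g_N-g_0)\to0$. Since $U_\ell$ and $S$ are unitary, $\norm{S^*g_N}=\norm{g_0}+o(1)$. Therefore $\norm{\Pi S^*g_N}=\norm{\Pi g_0}+o(1)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm.1}}
\label{sec.c}

\subsection{Powers of the scattering matrix}
\label{sec.mom}
A smooth function vanishes to infinite order at every density point of its zero set. Hence $D\kappa^q(\ell)=I$ for almost every line $\ell$ of least period $q$. By Proposition~\ref{prop.mp}, the product $U_{\kappa^{q-1}\ell}\cdots U_\ell$ is then a scalar $\gamma(\ell)\in\{\pm1,\pm i\}$. This defines the Maslov factor. For $\ell\notin\calL_K$ we have $q=1$, $\tau=0$ and $\gamma=1$, so $\mu_{\ell,k}$ is the point mass at $1$.

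\begin{lemma}
\label{lem.mom}
Every sequence $k\to\infty$ along which $N_D(k)=o(k^n)$ has a subsequence such that for almost every $\ell$ and all $p\in\mathbb Z$,
$$
(S^pe_\ell,e_\ell)-\int_\T z^p\,\dd\mu_{\ell,k}(z)\to0 .
$$
\end{lemma}
\begin{proof}
By \eqref{trace}, $\int\norm{\Pi S^je_\ell}^2\dd\ell=(2\pi/k)^n\rank\Pi\to0$. So along a subsequence, $\Pi S^je_\ell\to0$ for all $j\geq0$ and almost every $\ell$. By Lemmas~\ref{lem.reg} and~\ref{lem.S} and induction on $p\geq0$,
$$
S^pe_\ell=\exp\Bigl(ik\sum_{j=0}^{p-1}T(\kappa^j\ell)\Bigr)g^{(p)}+o(1),
$$
where $g^{(p)}$ is a packet on $\kappa^p\ell$ with profile $U_{\kappa^{p-1}\ell}\cdots U_\ell\phi$. If $\kappa^p\ell\neq\ell$, then $(S^pe_\ell,e_\ell)\to0$. Otherwise either $p=0$ or the least period $q$ divides $p$, and in the latter case $(S^pe_\ell,e_\ell)=(\gamma e^{ik\tau})^{p/q}+o(1)$. These are the moments of $\mu_{\ell,k}$. The last relation also shows that $\gamma$ is measurable. Negative $p$ are treated by conjugation.
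\end{proof}

\subsection{Passage to continuous functions}
\begin{lemma}
\label{lem.cont}
The asymptotics \eqref{main} holds along every sequence $k\to\infty$ with $N_D(k)=o(k^n)$.
\end{lemma}
\begin{proof}
It suffices to consider the subsequence given by Lemma~\ref{lem.mom}. The functionals $\varphi\mapsto(\varphi(S)e_\ell,e_\ell)$ and $\mu_{\ell,k}$ on $C(\T)$ have norms at most $1$. By the Weierstrass theorem, their difference tends to zero on every continuous $\varphi$, for almost every $\ell$. Dominated convergence and $\varphi(1)=0$ give
$$
\int_{\abs{\xi}\leq2}(\varphi(S)e_\ell,e_\ell)\,\dd\ell=\int_{\calL_K}\int_\T\varphi\,\dd\mu_{\ell,k}\,\dd\ell+o(1).
$$

For $\abs{\xi}>2$ we apply \eqref{quasi} to $u=(1-\chi)W_0e_\ell$, where $\chi\in C_0^\infty(B_1)$ equals $1$ near $K$. The data of $u$ are $(e_\ell,e_\ell)$. On $B_1$, each integration by parts in the integral defining $W_0e_\ell$ gains a factor $\e/\abs{\xi}$. Hence $(I-\Pi)(S^*-I)e_\ell=O((k\abs{\xi})^{-\infty})$ uniformly in $\w$. Using \eqref{trace} once more, we get
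$$
\int_{\abs{\xi}>2}\abs{(\varphi(S)e_\ell,e_\ell)}\,\dd\ell
\leq C\int_{\abs{\xi}>2}\norm{(S^*-I)e_\ell}^2\dd\ell
\leq Ck^{-n}\rank\Pi+o(1)\to0 .
$$
It remains to apply \eqref{trace} to $A=\varphi(S)$.
\end{proof}

\subsection{The exceptional set}
We need Ivrii's theorem and a genericity statement in the spirit of \cite{PS}.

\begin{proposition}[\cite{Iv}]
\label{prop.ivrii}
Suppose that the periodic billiard trajectories in a bounded domain with $C^\infty$ boundary have measure zero. Then the number of its Dirichlet eigenvalues below $k^2$ is $c_0k^d-c_1k^{d-1}+o(k^{d-1})$, where $c_0$ and $c_1$ are proportional to its volume and surface area.
\end{proposition}

\begin{lemma}
\label{lem.gen}
Let $Y_a=\{\Phi_a=0\}\subset G$ be a random perturbation of a hypersurface, and let $Y'$ be a fixed hypersurface, possibly empty, disjoint from $G$. Consider the closed chains on $Y_a\cup Y'$ which have a vertex on $Y_a$ and always meet $Y_a$ from the side $\Phi_a>0$. Almost surely, their initial lines form a null set.
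\end{lemma}
\begin{proof}
Fix the number $N$ of vertices and freeze the $a_\alpha$ with $\abs{\alpha}>2N$. The chains fall into countably many families depending smoothly on $\ell_0$ and on the remaining $a_\alpha$. By Fubini's theorem, it suffices to show that in each family the set $\{(a,\ell_0):\ell_N=\ell_0\}$ has no density point in the interior of the parameter range.

Suppose that it has one. At this point $\ell_N$ and $\ell_0$ agree to infinite order. Let $f(x)=\prod_y\abs{x-y}^2$, where $y$ runs over the distinct vertices on $Y_a$ of the corresponding chain. Consider the mirrors $\Phi_a+sf=0$, with the normal $\mathbf n_s=\nabla(\Phi_a+sf)$. On them $\mathbf n_s\cdot\dd x_j=-f(x_j)\dd s$, so in the variables $(s,\ell_0)$ the first equality in \eqref{dT} becomes
$$
\dd T=\lambda_0-\lambda_N+H\,\dd s,\qquad
H=-2\sum_j\frac{\w_{j-1}\cdot\mathbf n_s(x_j)}{\abs{\mathbf n_s(x_j)}^2}f(x_j),
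$$
where the sum is over the vertices on the perturbed mirror.

The form $\dd H\wedge\dd s=\dd\lambda_N-\dd\lambda_0$ vanishes to infinite order at our point, and $H=0$ there. So $H$ vanishes there to infinite order in $\ell_0$. On the other hand, $\w_{j-1}\cdot\mathbf n_s<0$ in every term. Hence $H\geq c\abs{x_j-y_j}^2$ with $c>0$, where $y_j$ is the position of $x_j$ at our point. As $\ell_0\mapsto x_j$ is a submersion, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.1}]
Take $D=B_4$ and $E=\{k\geq1:N_D(k)\neq0\}$. By domain monotonicity, the $j$th eigenvalue of $D\setminus K$ is at least $cj^{2/d}$. It therefore contributes to $E$ a set of measure $O(j^{-1-1/d})$. So $E$ has finite measure, and Lemma~\ref{lem.cont} gives \eqref{main}.

Under the additional hypotheses, let $D$ be bounded by a small random perturbation of the sphere $25-\abs{x}^2=0$. The periodic trajectories in $D\setminus K$ which avoid $\partial D$ have measure zero by assumption. The others have measure zero almost surely, by Lemma~\ref{lem.gen}. For such a $D$, Proposition~\ref{prop.ivrii} gives $N_D(k)=o(k^n)$ as $k\to\infty$, and Lemma~\ref{lem.cont} applies to every sequence.
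\end{proof}

\section{Proofs of Theorems~\ref{thm.2} and~\ref{thm.3}}
\label{sec.d}
The dot product is extended bilinearly to complex vectors. A non-zero vector $v$ with $v\cdot v=0$, or a line with such a direction, is called \emph{isotropic}. The isotropic directions form a projective quadric $\mathcal Q$ of dimension $n-1$. For $d\geq3$ it is irreducible and lies in no hyperplane. For $d=2$ it is a pair of conjugate points. The isotropic lines form a variety of dimension $2n-1$.

\subsection{Proof of Theorem~\ref{thm.2}}
1) Consider a family of chains parametrised analytically by $\ell_0$ in a connected open set $\mathcal U\subset\calL$. Suppose that the chain is closed for a set of $\ell_0$ of positive measure. Then it is closed for all $\ell_0\in\mathcal U$, and by \eqref{dT}, $T$ is constant. It suffices to show that this constant is zero.

Shrinking $\mathcal U$, we write $\ell_0=\{b+sv:s\in\R\}$ with
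$$
b=(b_1,\dots,b_n,0),\qquad v=(v_1,\dots,v_n,1),\qquad \w_0=v/t,\qquad t^2=v\cdot v .
$$
The $2n$ functions $b_1,\dots,b_n,v_2,\dots,v_n,t$ on $\mathcal U$ are algebraically independent. Let $\mathbb F_0$ be the field they generate over $\C$, and let $\mathbb F$ be obtained by adjoining the coordinates of all $x_j$ and $\w_j$. The extension $\mathbb F/\mathbb F_0$ is algebraic, because each $x_j$ is an isolated zero of $P$ on $\ell_{j-1}$, and $\w_j$ is a rational function of $x_j$ and $\w_{j-1}$.

Let $\Bbbk$ be an algebraic closure of $\C(b_1,\dots,b_n,v_2,\dots,v_n)$. The inclusion of $\mathbb F_0$ in the field $\Bbbk((t))$ of Laurent series extends to an embedding of $\mathbb F$ in an algebraic closure of $\Bbbk((t))$. Fix such an embedding. Call an element \emph{even} if it lies in $\Bbbk((t^2))$, and \emph{odd} if it lies in $t\,\Bbbk((t^2))$. We shall prove that
\begin{equation}
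\label{parity}
\text{all $x_j$ are even and all $\w_j$ are odd.}
\end{equation}
Then $T$ is odd by \eqref{defT}. Being a constant, it is zero.

2) Assume (A). Let $R=\Bbbk[[t^2]]$, and let a bar denote the value at $t=0$. By the \emph{degree} of a point or a line over $\Bbbk$ we mean the transcendence degree over $\C$ of its field of definition. We prove by induction on $j$ that

\smallskip
$(*)$ $\ell_j$ passes through a point of $R^d$, we have $t\w_j\in R^d$, and the reduction $\bar\ell_j$ is an isotropic line of degree $2n-1$ with direction $\overline{t\w_j}\neq0$.
\smallskip

For $j=0$ this holds because $v_1$, a square root of $t^2-1-v_2^2-\dots-v_n^2$, lies in $R$.

Assume $(*)$ for $j-1$. Changing notation, write $\ell_{j-1}=\{b+sv\}$ with $b\in R^d$ and $v=t\w_{j-1}$. Since $\nabla P(x_j)\neq0$ on $\mathcal U$, exactly one irreducible complex factor $P_j$ of $P$ vanishes at $x_j$. It is proportional to its conjugate, so we may take it real, and then it satisfies (A). Let $V\subset\C^d$ be its zero set. The polynomial $\nabla P_j\cdot\nabla P_j$ does not vanish identically on $V$, since it is positive at the real vertices.

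Lines with a given direction depend on $n$ parameters. So by $(*)$ the direction $[\bar v]$ has degree $n-1$, that is, it is a generic point of a component of $\mathcal Q$. By (A), the leading form of $P_j$ does not vanish at $\bar v$; for $d=2$ we use here that it is real. Thus the polynomial $s\mapsto P_j(b+sv)$ over $R$ has an invertible leading coefficient.

Let $\bar x$ be \emph{any} point of $\bar\ell_{j-1}\cap V$. The pair $(\bar x,[\bar v])$ determines $\bar\ell_{j-1}$, so it has degree $2n-1$. It is therefore a generic point of a component of $V\times\mathcal Q$. It follows that the vector $\bar{\mathbf n}=\nabla P_j(\bar x)$ satisfies
\begin{equation}
\label{nondeg}
\bar{\mathbf n}\cdot\bar{\mathbf n}\neq0,\qquad \bar{\mathbf n}\cdot\bar v\neq0 .
\end{equation}
For $d\geq3$ the second relation holds because $\mathcal Q$ lies in no hyperplane. For $d=2$ it follows from the first.

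By \eqref{nondeg}, all roots of $P_j(\bar b+s\bar v)$ are simple. By Hensel's lemma, all roots of $P_j(b+sv)$ lie in $R$. Hence $x_j\in R^d$, and with $\mathbf n=\nabla P_j(x_j)$,
$$
v'=t\w_j=v-2\,\frac{v\cdot\mathbf n}{\mathbf n\cdot\mathbf n}\,\mathbf n\in R^d .
$$
The vector $\bar v'$ is isotropic. The pairs $(\bar x_j,[\bar v'])$ and $(\bar x_j,[\bar v])$ are rational functions of each other, so both have degree $2n-1$. Since $\bar{\mathbf n}\cdot\bar v'=-\bar{\mathbf n}\cdot\bar v\neq0$, the line $\bar\ell_j$ does not lie in $V$. So $\bar x_j$ is algebraic over the field of definition of $\bar\ell_j$, and $\bar\ell_j$ has degree $2n-1$. This proves $(*)$ and \eqref{parity}.

3) Assume (B). For a line with direction $\w=(\w^1,\w^2)$ and a point $c\in\R^2$, put $z=\w^1+i\w^2$ and $p_c=\det(x-c,\w)$, where $x$ is any point of the line. The form $\dd p_c\wedge\dd z/z$ does not depend on $c$ and is a constant multiple of the symplectic form. It is therefore the same for all lines of the chain.

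The derivations $\partial/\partial b_1$ and $t\,\partial/\partial t$ extend uniquely to algebraic extensions, so we may compute this form in $\Bbbk((t))$. For $\ell_0$ we have $p_0=b_1/t$ and $z=(v_1+i)/t$, where $v_1^2=t^2-1$. So $z$ depends on $t$ only and has order $\pm1$. Hence
\begin{equation}
\label{pole}
\dd p_c\wedge\frac{\dd z}{z}=\bigl(\pm t^{-1}+O(1)\bigr)\,\dd b_1\wedge\frac{\dd t}{t}.
\end{equation}

Suppose that $\ell_{j-1}$ has an even point and an odd direction $\w$, as $\ell_0$ does. If the next mirror is straight, then $x_j$ is clearly even. Let it be a circle with centre $c$ and radius $r$. Then $p_c$ is odd, and
$$
x_j=c+p_c\,(\w^2,-\w^1)+h\w,\qquad h^2=r^2-p_c^2 .
$$
Both logarithmic derivatives $z^{-1}\partial z/\partial b_1$ and $z^{-1}t\,\partial z/\partial t$ lie in $\Bbbk[[t]]$. So \eqref{pole} forces $p_c$ to have a pole at $t=0$. Thus $h=\pm ip_c(1-r^2p_c^{-2})^{1/2}$ is odd, and $x_j$ is even. In both cases the normal at $x_j$ is even, so $\w_j$ is odd. This proves \eqref{parity} and the theorem. \qed

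\subsection{Unions of balls}
\begin{lemma}
\label{lem.balls}
For a finite union of disjoint closed balls, the initial lines of closed chains which always meet the balls from outside form a null set.
\end{lemma}
\begin{proof}
1) Fix the sequence of balls, and split it into maximal blocks of consecutive reflections in the same ball. Consider a ball with centre $c$ and radius $r$, and a line through $c+y$ with direction $\w$. The reflection is given by
\begin{equation}
\label{sphere}
x-c=y-(y\cdot\w+h)\w,\qquad \w'=\w+2hr^{-2}(x-c),\qquad h^2=(y\cdot\w)^2+r^2-y\cdot y,
\end{equation}
with $h>0$. The bivector $y\wedge\w$ and the number $h$ are conserved within a block. Three successive directions in a block satisfy
\begin{equation}
\label{rec}
\w''=(2-4h^2r^{-2})\w'-\w .
\end{equation}

These formulas make sense for complex lines with $\w\cdot\w=1$, with a choice of the root $h$ in each block. For $e\in\C^d$, the product of $e\cdot(\w_N-\w_0)$ over all choices is a polynomial in $(e,\w_0,\xi_0)$. If the lemma fails, this polynomial vanishes for a set of real lines of positive measure. It then vanishes on the irreducible variety of all complex lines. So for \emph{every} complex initial line, some choice of roots gives $\w_N=\w_0$. We show that this is false near an isotropic line.

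2) Consider a sequence of complex lines entering a block. Suppose that they pass through points tending to a real point $b$ outside the ball, and that $\w=\rho(v+o(1))$, where $\abs{\rho}\to\infty$ and $v$ is isotropic. Put $y=b-c$, and assume $y\cdot v\neq0$. Along a subsequence, $h/\rho\to\pm y\cdot v$.

For the plus sign, \eqref{sphere} gives $\w'=-4h^2r^{-2}\rho(v+o(1))$. For the minus sign it gives
$$
x-c\to y+\frac{r^2-\abs{y}^2}{2\,y\cdot v}\,v,\qquad
\w'=\frac{\abs{y}^2}{r^2}\,\rho\,(\sigma_yv+o(1)),
$$
where $\sigma_y$ is the reflection in $y^\perp$. By \eqref{rec}, each further reflection in the block multiplies the leading term by $-4h^2r^{-2}$. So the outgoing direction is $\rho'(v'+o(1))$ with $v'\in\{v,\sigma_yv\}$, and the number $\vartheta=\lim\rho/\rho'$ equals $0$ or $r^2/\abs{y}^2$. In both cases $\vartheta<1$.

Since $y\wedge v'=y\wedge v$, conservation of the bivector shows that the outgoing lines converge to a line through $b'=c+\vartheta y$. This point is real and lies inside the ball, hence outside the ball of the next block.

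3) Start with a real point $b$ outside the first ball. The points $b'$ and the reflections $\sigma_y$ which can arise are finite in number and do not depend on $v$. We can therefore choose an isotropic $v$ so that the condition $y\cdot v\neq0$ holds at every stage, for all choices of signs. Take the lines through $b$ with directions $\w_0=\rho v+\overline v/(2\rho\abs{v}^2)$, where $\overline v$ is the complex conjugate and $\rho\to\infty$. The maps $\sigma_y$ preserve the Hermitian norm. Applying step 2 to each block, we find that $\liminf\abs{\w_N}/\abs{\w_0}>1$ for every choice of roots. This contradicts step 1.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.3}}
A periodic point $\ell\in\calL_K$ of $\kappa$ starts a closed chain with $T=\tau(\ell)$. This chain meets $K$ from outside, and so does a periodic billiard trajectory in $\Omega$.

(i) By Lemma~\ref{lem.balls} or Lemma~\ref{lem.gen}, both kinds of periodic orbits have measure zero. Theorem~\ref{thm.1} then gives \eqref{equi}.

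(ii) We may assume that $P$ has no repeated factors. Then its critical zeros form a set of dimension less than $n$, which almost every ray avoids. By Theorem~\ref{thm.2}, $\tau(\ell)=0$ for almost every periodic $\ell$. So $\mu_{\ell,k}$ does not depend on $k$, and it is either $m$ or a measure on roots of unity. If $K$ is convex with non-empty interior, each reflected line enters $K$ strictly before it reaches the point of reflection. All terms in \eqref{perim} are then negative, so $\tau<0$ and almost no line in $\calL_K$ is periodic. Finally, periodic billiard trajectories in $\Omega$ have $T>0$ and hence have measure zero. For smooth $K$ this gives $E=\varnothing$.

(iii) Write $x=(x^1,\dots,x^d)$, let $\sigma_j$ be the reflection in the hyperplane $x^j=0$, and put $\sigma=\sigma_1\sigma_2$. Start from the double wedge $\{x^1x^2\leq0,\ \abs{x}\leq10\}$. Smooth it within distance $1/2$ of its edges, adding a neck along $x^1=x^2=0$, to obtain a smooth connected obstacle $K=\sigma K$.

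Consider the ray which arrives in the direction of $(-1,-1,0,\dots,0)$, is reflected at $(1,0,\dots,0)$ and at $(0,1,0,\dots,0)$, and escapes. All nearby rays are also reflected once in each of the two hyperplanes. So $\kappa(\ell)=\sigma\ell\neq\ell$ and $T(\ell)=0$ on an open set $\mathcal U$. By symmetry, the lines of $\mathcal U$ have period $2$ and $\tau=0$.

For the mirror $x^j=0$, the packet $g'=-g\circ\sigma_j$ solves the problem of Lemma~\ref{lem.refl} exactly, so $Uf=-f\circ\sigma_j$. Hence $\gamma=1$ on $\mathcal U$. By Theorem~\ref{thm.1}, for every test function $\varphi\geq0$,
$$
\liminf_{k\to\infty,\ k\notin E}(2\pi/k)^n\Tr\varphi(S(k))\geq\tfrac12\abs{\mathcal U}\,\varphi(-1).
$$
This contradicts \eqref{equi} when $\varphi$ is a narrow peak at $-1$. \qed

\end{document}
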